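# The optimal competitive ratio of online node-weighted Steiner forest

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borst, Eliáš and Venzin gave an $O(\log k\log n)$-competitive algorithm for online prize-collecting node-weighted Steiner forest with $n$ vertices and $k$ requests. We show that for $2\le k\le n$ and maximum degree $\Delta\ge3$, the optimal randomized competitive ratio is
$$\Theta\Big(\log k+\log n\cdot\log\Big(1+\frac{\min\{k,\Delta\}}{\log n}\Big)\Big).$$
Our upper bound depends only on the degrees in the optimal forest, and it loses only a constant factor on penalties. Our lower bound is unconditional, and it removes the $\log\log$ gap for online set cover. We also obtain ratio $O(\log nk)$ for the prize-collecting problem in random order, answering a question of Koutsoutis, Lerner, Levin and Yu.

## 1. Introduction

A connected graph $G=(V,E)$ with $n\ge 2$ vertices and weights $w_v\ge0$ is known in advance. Requests $(s_i,t_i,p_i)$, $i=1,\dots,k$, arrive online, with $s_i\ne t_i$ and $p_i\in[0,\infty]$. The algorithm buys vertices irrevocably. On each request it must connect $s_i$ to $t_i$ through bought vertices or pay the penalty $p_i$. The adversary is oblivious.

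For a forest $F\subseteq G$, let $w(F)$ be its vertex weight, and let $\pi(F)$ be the total penalty of the requests it does not connect. Then $\mathrm{OPT}=\min_F (w(F)+\pi(F))$. We write $\log$ for $\log_2$.

### Previous results

**Upper bounds.** After work of Naor, Panigrahi and Singh [NPS] and of Hajiaghayi, Liaghat and Panigrahi [HLP], the best known ratio is $O(\log k\log n)$, due to Borst, Eliáš and Venzin [BEV]. Borst and Venzin [BV] extended it to rent-or-buy.

Without penalties, two special cases have other bounds. In maximum degree $\Delta$, moving the weights to the edges and applying Berman and Coulston [BC] gives $O(\Delta\log k)$. For graphs excluding a fixed minor, [HLP] give $O(\log k)$, with a constant that depends on the minor.

**Random order.** Koutsoutis, Lerner, Levin and Yu [KLLY] obtained $O(\log n)$ without penalties and $O(\log n+\log^2k)$ with penalties. They left improving the latter as an open question.

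**Lower bounds.** Imase and Waxman [IW] proved $\Omega(\log k)$. The stronger bounds come from online set cover with $m$ sets and $N$ elements. Alon et al. [AAABN] proved
$$\Omega\Big(\frac{\log m\log N}{\log\log m+\log\log N}\Big)$$
for deterministic algorithms. Levin [L] recently proved the same bound for randomized algorithms, with the set system revealed online. The bound $\Omega(\log m\log N)$ of Korman [K] applies to polynomial-time algorithms and assumes $\mathsf{NP}\not\subseteq\mathsf{BPP}$.

### New results

Define
$$\psi(x)=\log n\cdot\log\Big(1+\frac{x}{\log n}\Big).$$
This function is increasing and concave in $x$, and increasing in $n$. It satisfies $\psi(x)\le 2x$ for all $x\ge 0$, and $\psi(x)\ge x$ for $x\le\log n$.

**Theorem 1.** There is a randomized polynomial-time online algorithm such that, for every request sequence and every forest $F\subseteq G$,
$$\mathbb E[\mathrm{ALG}]\le O(1)\cdot\Big(\pi(F)+\sum_{v\in F}w_v\big(\log 2k+\psi(\deg_F v)\big)\Big).$$
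The algorithm needs no knowledge of $k$, $\mathrm{OPT}$ or the degrees in $F$.

A minimal optimal forest is a union of at most $k$ paths, so its degrees are at most $\min\{2k,\Delta\}$. This gives the upper bound in the next theorem.

**Theorem 2.** Let $2\le k\le n$ and $\Delta\ge3$. On instances with at most $n$ vertices, at most $k$ requests and maximum degree at most $\Delta$, the optimal randomized competitive ratio is
$$\Theta\big(\log k+\psi(\min\{k,\Delta\})\big).$$
The lower bound holds for Steiner tree without penalties, and for algorithms with unlimited running time.

The bound is always $O(\log k\log n)$. Some examples:

| Regime | Previous upper bound | Optimal ratio |
|---|---|---|
| $k=n^{\Theta(1)}$, $\Delta=\log n$ | $O(\log^2n)$ | $\Theta(\log n)$ |
| $k=n^{\Theta(1)}$, $\Delta=\log^c n$, fixed $c>1$ | $O(\log^2n)$ | $\Theta(\log n\log\log n)$ |
| $k=\log n\log\log n$, all graphs | $O(\log n\log\log n)$ | $\Theta(\log n\log\log\log n)$ |
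| $k=n^{\Theta(1)}$, all graphs | $O(\log^2n)$ | $\Theta(\log^2n)$ |

By Theorem 1, the first two upper bounds hold in every graph, provided some optimal forest has such degrees. In the last row the bound of [BEV] cannot be improved, and the new result is the unconditional matching lower bound.

**Theorem 3.** Let $m$ be large and $\log^3m\le N\le m$. Every randomized algorithm for unweighted online set cover with $m$ sets and $N$ elements has ratio $\Omega(\log m\log N)$, even if it knows the set system in advance.

This matches the upper bound of [AAABN].

**Theorem 4.** Suppose that at most $k$ requests arrive in uniformly random order, with $k$ known. Then there is a polynomial-time $O(\log nk)$-competitive algorithm for the prize-collecting problem. In particular, the ratio is $O(\log n)$ when the requested pairs are distinct.

**Theorem 5.** Suppose every simple minor of $G$ has at most $\gamma$ times as many edges as vertices, for a known $\gamma\ge1$. Then there is a polynomial-time $O(\log 2k+\gamma)$-competitive algorithm, which is deterministic if all penalties are infinite.

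For $K_h$-minor-free graphs, the Kostochka–Thomason theorem gives $\gamma=O(h\sqrt{\log h})$. The dependence on the excluded minor is therefore only additive.

### Ideas and credit

Our framework uses the augmented greedy step of [BC] and the ball boundaries of [HLP, BEV]. Penalties are handled by a coin flip, as is standard for rent-or-buy problems [AAB].

The sampling rule in Section 3 is a normalized form of the randomized winnowing of Berman and DasGupta [BD]. They proved a bound of similar shape for set cover, in terms of the maximum set size. Lemma 8 adapts a supermartingale argument of [BEV]. The main new step is to charge sampling failures to the *edges of $F$*, rather than to requests.

The lower bound uses a set gadget in the style of Lund and Yannakakis [LY], and a variant of the random-path amplification of [K, L]. Its new ingredient is the two-server private information retrieval scheme of Chor, Goldreich, Kushilevitz and Sudan [CGKS].

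Theorem 4 uses the LearnOrCover method [GKL], as [KLLY] do. The new step is to replace each penalty by a random radius that does not depend on the purchases made so far.

## 2. A common framework

Attach a pendant vertex of weight zero to every vertex, and move all requests to these pendants. This changes no costs. It raises degrees in $F$ by at most one, which is harmless because $\psi(x+1)\le\psi(x)+2$. Terminals now have weight zero, and the set $V_+$ of positive-weight vertices has size at most $n$.

Let $d(u,v)$ be the least weight of a $u$–$v$ path, counting both ends. It is symmetric and satisfies the triangle inequality. A *scale* is a number $r=2^j$ with $j\in\mathbb Z$. Put
$$B(s,r)=\{u: d(s,u)<r\},\qquad H(s,r)=\{v: w_v\ge r\text{ and $v$ has a neighbour in }B(s,r)\}.$$

The algorithm maintains the following growing sets:

- the set $S$ of bought vertices, initially all vertices of weight zero;
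- a set $Q\subseteq S$ of *hubs*, initially empty;
- for each scale $r$, a set $C_r$ of terminals called *$r$-centers*, initially empty.

The *$r$-anchors* are the vertices of
$$A_r=C_r\cup\{v\in Q:w_v\ge r\}\subseteq S.$$
A terminal $s$ is *$r$-anchored* if there is a path from $s$ to some $a\in A_r$ whose vertices other than $a$ have total weight less than $4r$. An $r$-anchored terminal stays $r$-anchored.

**Processing request $i$.**

1. Find an $s_i$–$t_i$ path $P$ minimizing $c_i=w(P\setminus S)$. Draw $U_i$ uniformly from $(0,1]$.
2. If $c_i=0$, the pair is already connected. If $c_i>p_i/U_i$, pay the penalty.
3. If neither holds, *accept* the request at the scale $r$ with $8r\le c_i<16r$.
   - *Merge step.* If both ends are $r$-anchored, buy $P$ and the two paths to the anchors.
   - *Center step.* Otherwise buy $P$, and add to $C_r$ an end $s$ that is not $r$-anchored.
4. Apply a *hub rule*, which may buy vertices and add them to $Q$.

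Only the hub rule creates hubs. Each of our algorithms has its own rule, and the rule of Section 5 also creates extra centers. The following two properties are immediate for center steps, and we will check them for the extra centers.

**(P1)** If request $i$ creates an $r$-center, then that center is an end of the request, and $d(s_i,t_i)\ge8r$.

**(P2)** Distinct $r$-centers are at distance at least $4r$. Hence the balls $B(s,2r)$, $s\in C_r$, are disjoint.

Let $Y=\sum_r r|C_r|$, evaluated at the end of the sequence.

**Lemma 6.** $\mathbb E[\mathrm{ALG}]\le 80\,\mathbb E[Y]+81\,\mathbb E[w(Q)]$.

*Proof.* Consider a merge step at scale $r$. Before the step, its two anchors lie in different components of $G[S]$, since otherwise $c_i<8r$. After it, they lie in the same component. The number of components containing an $r$-anchor can rise only when an $r$-anchor is added, and then by at most one. So there are at most $|A_r|$ merge steps at scale $r$.

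Let $\Sigma$ be the sum of the scales of all accepted requests. The scales $r\le w_v$ sum to at most $2w_v$, so
$$\sum_r r|A_r|\le Y+2w(Q).\tag{1}$$
Center steps contribute at most $Y$ to $\Sigma$. Thus $\Sigma\le2Y+2w(Q)$.

The paths bought for a request accepted at scale $r$ cost at most $24r$. Given the past, a request with $c_i>0$ is accepted with probability $q_i=\min\{1,p_i/c_i\}$. Its expected penalty is zero if $q_i=1$, and otherwise at most $p_i=q_ic_i\le16q_ir$. So the expected total penalty is at most $16\,\mathbb E[\Sigma]$. Altogether, $\mathbb E[\mathrm{ALG}]\le40\,\mathbb E[\Sigma]+\mathbb E[w(Q)]$. ∎

Now fix a forest $F$. Since $q_ic_i/8\le p_i/8$,
$$\mathbb E[\text{total scale of center steps of requests not connected by }F]\le\pi(F)/8.\tag{2}$$

Next consider an $r$-center $s$ created by a request that $F$ connects. Walk along $F$ from $s$ towards the other end of the request. Let $v$ be the first vertex at which the accumulated weight is at least $r$; it exists by (P1). Since $w_s=0$, it has a predecessor $u$, and $u\in B(s,r)$.

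Call the center *light* if $w_v<r$, and *heavy* otherwise. A heavy center has $v\in H(s,r)$, and we say that it *uses the slot* $(v,u,r)$. Let $Y_v$ be the total scale of the heavy centers that use slots $(v,\cdot,\cdot)$.

**Lemma 7.** Each slot is used at most once. The light centers have total scale at most $(\log k+4)\,w(F)$.

*Proof.* A center $s$ that uses $(v,u,r)$ has $u\in B(s,r)$, so the first claim follows from (P2).

For a light $r$-center $s$, the walk up to and including $v$ has weight in $[r,2r)$. It therefore lies in $F\cap B(s,2r)$. By (P2), these walks are disjoint for fixed $r$. Hence scale $r$ contributes at most $\min\{w(F),2kr\}$, and it contributes nothing if $r>w(F)$.

The scales $r\le w(F)/(2k)$ contribute at most $2w(F)$ in total. At most $\log k+2$ other scales contribute. ∎

Consequently, if the hub rule creates no extra centers,
$$\mathbb E[Y]\le \frac{\pi(F)}8+(\log k+4)\,w(F)+\sum_{v\in F}\mathbb E[Y_v].\tag{3}$$

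## 3. Proof of Theorem 1

**Hub rule.** Initially $x_v=1/n$ for $v\in V_+$. Write $x(W)=\sum_{v\in W}x_v$. After a center step that adds $s$ to $C_r$, put $H=H(s,r)$ and compute
$$\delta_v=\frac r{w_v}\cdot\frac{x_v}{\max\{1,x(H)\}}\in[0,1]\qquad(v\in H).$$
Independently for each $v\in H$, make $v$ a hub with probability $\delta_v$. Whatever the outcome, increase $x_v$ by $\delta_v$.

A request takes $O(1)$ shortest-path computations, together with $O(n)$ further arithmetic operations and random draws.

Since $\sum_{v\in H} w_v\delta_v\le r$, we have $\mathbb E[w(Q)]\le\mathbb E[Y]$. Lemma 6 gives
$$\mathbb E[\mathrm{ALG}]\le161\,\mathbb E[Y].\tag{4}$$

**Lemma 8.** Fix $W\subseteq V_+$ and $\lambda\ge1$. The probability that, at some time between requests, both $x(W)>\lambda$ and $W\cap Q=\emptyset$ is at most $e^{1-\lambda}$.

*Proof.* Let $M=\mathbf 1[W\cap Q=\emptyset]\,e^{x(W)}$. Initially $M\le e$. Condition on everything that precedes the coin flips of one application of the hub rule. That application multiplies $M$ in expectation by
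$$\prod_{v\in W\cap H}(1-\delta_v)e^{\delta_v}\le1.$$
So $M$ is a nonnegative supermartingale. Stop it when the event first occurs, or at the end of the sequence, and apply Markov's inequality. ∎

**Lemma 9.** For every $v\in F$, we have $\mathbb E[Y_v]\le8\,w_v\,\psi(\deg_Fv)$.

*Proof.* Assume $w_v>0$, and let $g=\deg_Fv$. A slot $(v,u,r)$ has $uv\in F$ and $r\le w_v$. So the scales of all slots at $v$ sum to at most $2gw_v$. If $g\le\log n$, Lemma 7 gives $Y_v\le2gw_v\le2w_v\psi(g)$.

Suppose $g>\log n$, and set $\lambda=1+\ln(g/\log n)$. Call a center counted in $Y_v$ *good* if $x(H(s,r))\le\lambda$ just before its creation, and *bad* otherwise.

*Good centers.* A good $r$-center multiplies $x_v$ by at least
$$1+\frac r{\lambda w_v}\ge2^{r/(\lambda w_v)}.$$
Just before this update $x_v\le\lambda$, so just after it $x_v\le2\lambda$. The value $x_v$ starts at $1/n$ and never decreases. Hence the good centers have total scale at most $w_v\lambda\log(2\lambda n)$.

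*Bad centers.* Fix a slot $(v,u,r)$ and define
$$W=\{y: w_y\ge r\text{ and $y$ has a neighbour in }B(u,2r)\}.$$
Which terminal uses the slot may depend on the algorithm's coins, but $W$ does not.

If $s$ uses the slot, then $d(s,u)<r$, and so
$$B(s,r)\subseteq B(u,2r)\subseteq B(s,3r).$$
The first inclusion gives $H(s,r)\subseteq W$. By the second, any hub in $W$ would make $s$ $r$-anchored. Thus, just before a bad center uses the slot, $x(W)>\lambda$ and $W\cap Q=\emptyset$.

By Lemma 8 this has probability at most $e^{1-\lambda}$. Each slot is used at most once. So the bad centers have expected total scale at most $2gw_ve^{1-\lambda}=2w_v\log n$.

Finally, $\lambda\le g\le n$ gives $\log(2\lambda n)\le3\log n$. Also $\lambda\le2\log(1+g/\log n)$ and $\log n\le\psi(g)$. The two contributions therefore sum to at most $(6+2)\,w_v\psi(g)$. ∎

Theorem 1 follows from (3), (4) and Lemma 9. ∎

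## 4. Lower bounds

**Proposition 10.** There is a constant $c\ge1$ with the following property. For all integers $1\le L\le D$, there are a set system, a distribution on request sequences, and a number $\nu$ such that:

1. There are at most $2^{cD}$ sets and at most $D^22^{cL}$ elements.
2. Every set and every request sequence has at most $D2^{cL}$ elements.
3. Every request sequence can be covered by $\nu$ sets.
4. Every deterministic online algorithm buys at least $LD\nu/10$ sets in expectation.

By averaging over its coins, every randomized algorithm then has ratio at least $LD/10$ on this fixed set system.

The sequence will have $D$ *phases*, each consisting of $L$ *stages*. Each stage reveals one symbol of a random message and forces new purchases. The optimum buys an encoding of the whole message. Random tags make old purchases useless after a few phases.

### 4.1 Two ingredients

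Let $\Gamma=\mathbb F_2^b$, where $q=2^b$ is the least power of two with $q\ge\max\{2,L^2\}$.

**A separating family.** There is a family $\mathcal A$ of $2^{O(L)}$ subsets of $\Gamma$ with this property: for all disjoint $X,X'\subseteq\Gamma$ with $|X|+|X'|\le L$, some $A\in\mathcal A$ avoids $X$ and contains $X'$.

Indeed, there are at most $(2q+1)^L$ such pairs. A uniformly random subset works for a given pair with probability at least $2^{-L}$. By a union bound, any number of random subsets exceeding $2^LL\ln(2q+1)$ suffices with positive probability.

**A code.** The following is the scheme of [CGKS], with our parameters.

**Lemma 11.** There are a set $\mathcal P$ of $\nu=2^{O(L)}$ positions, a set $\Lambda$ of $2^{O(D)}$ labels, and encodings $\sigma_z:\mathcal P\to\Lambda$ of the messages $z\in\Gamma^{LD}$, with the following property. For every $\tau\in[LD]$, there are a perfect matching $\mathcal M_\tau$ of $\mathcal P$ and a map $g_\tau:\Lambda\to\Gamma$ such that
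$$g_\tau(\sigma_z(p))+g_\tau(\sigma_z(p'))=z_\tau\qquad\text{for all }z\text{ and all }\{p,p'\}\in\mathcal M_\tau.\tag{5}$$

*Proof.* Let $a=\lceil L^{2/3}\rceil$ and $h=\lceil D/L\rceil\le 2D/L$. Since $ha^3\ge LD$, we can identify the indices $\tau$ with distinct tuples $(f,i,j,l)\in[h]\times[a]^3$.

Let $\mathcal P=(\mathbb F_2^a)^3$. For each $f\in[h]$, define $T_f:\mathcal P\to\Gamma$ by
$$T_f(\xi,\eta,\zeta)=\sum_{\tau=(f,i,j,l)}\xi_i\eta_j\zeta_l\,z_\tau .$$
The label $\sigma_z(p)$ lists $T_f(p)$ and $T_f(p+e)$, for all $f$ and all $3a$ unit vectors $e$. Its length in bits is
$$h(3a+1)b=O(DL^{-1/3}\log 2L)=O(D).$$
Let $\Lambda=\Gamma^{h(3a+1)}$.

Fix $\tau=(f,i,j,l)$. Let $e_1,e_2,e_3$ be the unit vectors of the coordinates $\xi_i,\eta_j,\zeta_l$. Match $p$ with $p'=p+e_1+e_2+e_3$. Let $g_\tau$ add the four label entries that hold $T_f(p)$, $T_f(p+e_1)$, $T_f(p+e_2)$ and $T_f(p+e_3)$.

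The left side of (5) is then the sum of $T_f$ over the eight points of $p+\operatorname{span}(e_1,e_2,e_3)$. Over these points, $\xi_i\eta_j\zeta_l$ sums to $1$ modulo $2$, and every other monomial of $T_f$ sums to $0$. ∎

### 4.2 Proof of Proposition 10

Orient each matched pair arbitrarily. Let $J=\lceil\log D\rceil$. For a *tag* $\omega\in\{0,1\}^D$, let $\omega[t]$ be its restriction to the coordinates in $\{t-J+1,\dots,t\}\cap[D]$. For each $t$, this restriction has at most $2D$ possible values.

**The set system.** There is one set for each triple $(p,\sigma,\omega)\in\mathcal P\times\Lambda\times\{0,1\}^D$.

There is one element $(\tau,p,p',y,A,u)$ for each stage $\tau$, pair $(p,p')\in\mathcal M_\tau$, symbol $y\in\Gamma$, subset $A\in\mathcal A$, and possible value $u$ of $\omega[t]$. Here $t=\lceil\tau/L\rceil$ is the phase of $\tau$. This element belongs to exactly the following sets:

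- the sets $(p,\sigma,\omega)$ with $\omega[t]=u$ and $g_\tau(\sigma)\in A$;
- the sets $(p',\sigma,\omega)$ with $\omega[t]=u$ and $g_\tau(\sigma)+y\notin A$.

**The requests.** Choose $z\in\Gamma^{LD}$ and $\omega^*\in\{0,1\}^D$ uniformly and independently. In stage $\tau$ of phase $t$, request, in a fixed order, all elements
$$(\tau,p,p',z_\tau,A,\omega^*[t]),\qquad (p,p')\in\mathcal M_\tau,\ A\in\mathcal A.$$

**Sizes.** There are $\nu|\Lambda|2^D$ sets and at most $LD^2\nu q|\mathcal A|$ elements. Each set has at most $LDq|\mathcal A|$ elements, and there are at most $LD\nu|\mathcal A|$ requests. This proves items 1 and 2.

**The optimum.** Take the $\nu$ sets $(p,\sigma_z(p),\omega^*)$, $p\in\mathcal P$. For a requested element, (5) gives
$$g_\tau(\sigma_z(p))=g_\tau(\sigma_z(p'))+z_\tau.$$
If this value lies in $A$, the set at $p$ covers the element. Otherwise the set at $p'$ does. This proves item 3.

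**The algorithm.** Call a set $(p,\sigma,\omega)$ *live* in phase $t$ if $\omega[t]=\omega^*[t]$. Only live sets cover requests of that phase.

Let $b_\tau$ be the number of sets bought in stage $\tau$, counting any initial purchases in stage 1. Let $N_\tau$ be the number of sets bought before stage $\tau$ that are live in its phase.

Condition on $\omega^*$ and $z_1,\dots,z_{\tau-1}$. This fixes those $N_\tau$ sets, while $z_\tau$ remains uniform. At least $\nu/2-N_\tau/L$ pairs $(p,p')\in\mathcal M_\tau$ carry at most $L$ of those sets.

Fix such a pair. Let $X$ and $X'$ be the sets of values $g_\tau(\sigma)$ of its previously bought live sets at $p$ and $p'$, respectively. Then
$$\Pr[X\cap(X'+z_\tau)\ne\emptyset]\le|X||X'|/q\le1/2.$$
If the intersection is empty, some $A\in\mathcal A$ avoids $X$ and contains $X'+z_\tau$. No earlier purchase covers the corresponding request. So the algorithm must buy a set at position $p$ or $p'$ during this stage. The pairs are disjoint, and therefore
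$$\mathbb E[b_\tau]\ge\frac\nu4-\frac{\mathbb E[N_\tau]}{2L}.\tag{6}$$

The purchases made in phase $t$ are independent of $\omega^*_{t+1},\dots,\omega^*_D$. Given those purchases, each is live in phase $t+j$ with probability at most $2^{-\min\{j,J\}}$. In expectation it is live in at most $2+D2^{-J}\le3$ of the phases $t,\dots,D$. Hence
$$\sum_\tau\mathbb E[N_\tau]\le3L\,\mathbb E[\mathrm{ALG}].$$
Summing (6) over all stages gives $\mathbb E[\mathrm{ALG}]\ge LD\nu/4-\tfrac32\mathbb E[\mathrm{ALG}]$, which is item 4. ∎

### 4.3 Proof of Theorem 3

Take $D=\lfloor(\log m)/c\rfloor$ and $L=\lfloor(\log N)/(3c)\rfloor$. For large $m$ we have $1\le L\le D$. There are at most $m$ sets, and at most $D^22^{cL}\le N^{2/3}N^{1/3}=N$ elements. The ratio is at least $LD/10=\Omega(\log m\log N)$. ∎

### 4.4 Proof of the lower bound in Theorem 2

A vertex of weight zero can be replaced by a zero-weight path with one vertex per incident edge. This preserves costs, and the new vertices have degree at most three. Call this operation *splitting*.

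**The term $\psi(\mu)$, where $\mu=\min\{k,\Delta\}$.** Represent each set of Proposition 10 by a vertex of weight one. Join it to a zero-weight root and to zero-weight vertices representing its elements. An element request becomes a request to connect that element to the root.

Every cover gives a Steiner tree of the same cost. Conversely, a path from an element to the root must use a set containing that element. So the ratio $LD/10$ is preserved.

Split all zero-weight vertices. After enlarging $c$, the graph has at most $2^{cD}$ vertices, and both its maximum degree and the number of requests are at most $D2^{cL}$.

If $\mu<2^c$, then $\psi(\mu)=O(1)$ and there is nothing to prove. Otherwise let $D_0=\lfloor(\log n)/c\rfloor$, which is at least $1$ because $\mu\le n$.

- If $\mu<2^cD_0$, take $L=1$ and $D=\lfloor\mu/2^c\rfloor$. The ratio is $\Omega(\mu)=\Omega(\psi(\mu))$.
- If $\mu\ge2^cD_0$, take $D=D_0$ and $L=\lfloor\log(\mu/D_0)/c\rfloor$. Then $1\le L\le D$. The ratio is $\Omega(\log n\cdot\log(\mu/D_0))$. This is $\Omega(\psi(\mu))$, because $\mu/D_0\ge\max\{2,\mu/\log n\}$.

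In both cases the instance respects the bounds $n$, $k$ and $\Delta$.

**The term $\log k$.** We recall the diamond construction of [IW]. Let $G_0$ be a single edge, with one end as the root. Obtain $G_j$ from $G_{j-1}$ by replacing each edge with two parallel paths of length two. Let $P_0=G_0$. Obtain $P_j$ from $P_{j-1}$ by replacing each edge with one of its two paths, chosen independently and uniformly.

Work in $G_h$ with unit edge costs. In round $j=1,\dots,h$, request the $2^{j-1}$ new vertices of $P_j$. The path $P_h$ shows that $\mathrm{OPT}\le2^h$.

Call an edge of $G_h$ live in round $j$ if it descends from an edge of $P_j$. Connecting a new vertex of $P_j$ requires at least $2^{h-j}$ edges descending from its two edges in $P_j$. These edge sets are disjoint for different new vertices. So after each round the algorithm owns at least $2^{h-1}$ live edges.

An edge bought in round $j$ is live in round $j+i$ with probability at most $2^{-i}$. Hence $2\,\mathbb E[\mathrm{ALG}]\ge h2^{h-1}$, and the ratio is at least $h/4$.

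Subdivide each edge by a vertex of weight one, give the original vertices weight zero, and split them. The resulting graph has $3\cdot4^h$ vertices and maximum degree at most three. Taking the largest $h$ with $3\cdot 4^h\le k$ gives $\Omega(\log k)$; for bounded $k$ the claim is trivial.

The larger of the two lower bounds is at least half their sum. ∎

## 5. Random order: proof of Theorem 4

First suppose that we know a number $\beta>0$ with $\beta\ge\mathrm{OPT}$. We give an algorithm of expected cost $O(\beta\log nk)$. Let $F$ be an optimal forest.

### The hub rule

Using the variable $U_i$ of the framework, give request $i$ the radius
$$R_i=\min\{d(s_i,t_i),\ p_i/U_i,\ \beta\}.$$
A pair $(s,r)$, with $r$ a scale, is *open* for request $i$ if:

- $s\in\{s_i,t_i\}$;
- $\beta/k\le r\le R_i/8$;
- $s$ is not $r$-anchored.

The *top pair* of the request is an open pair of largest scale, with ties broken in a fixed way.

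Maintain numbers $z_v$ for $v\in V_+$, initially $1$. Put $Z=\sum_v z_v$ and $x_v=\beta z_v/(w_vZ)$, so that $\sum_v w_vx_v=\beta$.

When a request arrives, record its top pair $(s,r)$ before step 1. If it has none, the hub rule does nothing. Otherwise put $H=H(s,r)$ and do the following in step 4, whether or not the request was accepted.

- Add $s$ to $C_r$.
- Make each $v\in V_+$ a hub independently with probability $1-e^{-rx_v/\beta}$.
- If $x(H)\le1$, multiply $z_v$ by $1+r/w_v$ for every $v\in H$.

Property (P1) holds because $8r\le R_i\le d(s_i,t_i)$. For (P2), note that $s$ was not $r$-anchored when the request arrived. The only other $r$-center that this request can create is its other end, which is at distance at least $8r$. So Lemmas 6 and 7 and inequality (2) apply.

### Analysis

Let $T$ be the total scale of the recorded top pairs. The hubs sampled for a top pair of scale $r$ have expected weight at most $r$. Hence $\mathbb E[w(Q)]\le\mathbb E[T]$.

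Suppose a request connected by $F$ makes a center step $(s,r)$. It was accepted, and $c_i\le d(s_i,t_i)\le\beta$, so $8r\le c_i\le R_i$. Thus either $r<\beta/k$, or $(s,r)$ was open and $r$ is at most the scale of the top pair. Together with (2), this gives
$$\mathbb E[Y]\le2\,\mathbb E[T]+\beta+\pi(F)/8.$$
By Lemma 6, it suffices to show that $\mathbb E[T]=O(\beta\log nk)$.

Define the *gain* of a top pair $(s,r)$ as $r\min\{1,x(H(s,r))\}$, using $x$ before the update. Let $K$ be the total gain of the recorded top pairs.

**Lemma 12.** $\mathbb E[K]\le16\beta\ln(1+k^2)$.

*Proof.* Attach the variables $U_i$ to the requests in advance, and condition on them. The order is still uniformly random.

Consider a time between requests, and let $I$ be the set of requests yet to arrive. For $i\in I$, let $r_i$, $H_i$ and $g_i$ be the scale, the set $H$ and the gain of its current top pair. If it has none, put $r_i=g_i=0$ and $H_i=\emptyset$.

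Let $\kappa_i$ be the sum of the scales of its open pairs, and let $\rho=\sum_{i\in I}\kappa_i$. Then $\kappa_i\le4r_i$. The quantity $\rho$ never increases, and it lies in $\{0\}\cup[\beta/k,k\beta]$.

Suppose $j\in I$ arrives next. If a vertex of $H_i$ becomes a hub, the top pair of $i$ ceases to be open. So the contribution of $i$ to $\rho$ drops by at least $r_i$ with probability at least
$$1-e^{-r_jx(H_i)/\beta}\ge\frac{r_j}{2\beta}\min\{1,x(H_i)\},$$
where we used $r_j\le\beta$. This also holds for $i=j$, whose contribution disappears altogether.

Let $\rho'$ be the next value of $\rho$. Averaging over $j$ gives
$$\mathbb E[\rho-\rho']\ge\frac1{|I|}\sum_{j\in I}\frac{r_j}{2\beta}\sum_{i\in I}g_i\ge\frac{\rho}{8\beta}\,\bar g,$$
where $\bar g=\frac1{|I|}\sum_{i\in I}g_i$ is the expected gain of the next request.

If $\rho=0$, then $\bar g=0$. Otherwise the potential $\ln(\rho+\beta/k)$ drops by at least $(\rho-\rho')/(2\rho)$, and hence by at least $\bar g/(16\beta)$ in expectation. Its total drop is at most $\ln(1+k^2)$. ∎

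An update multiplies $Z$ by $1+rx(H)/\beta$, and in an update $rx(H)$ equals the gain. So, at all times,
$$\log Z\le\log n+2K/\beta.$$
Every recorded top pair falls into at least one of four classes.

1. *$x(H)>1$.* The scale equals the gain, so these pairs have total scale at most $K$.
2. *$x(H)\le1$ and $H$ contains some $v\in F$.* Then $\log z_v$ rises by at least $r/w_v$. Since $z_v\le Z$, these pairs have total scale at most $w(F)\log Z\le\beta\log n+2K$.
3. *$F$ connects the request and $H\cap F=\emptyset$.* These pairs are distinct light centers. By Lemma 7, their total scale is at most $(\log k+4)\beta$.
4. *$F$ does not connect the request.* Splitting at $U_i=1/k$ gives $\mathbb E[R_i]\le\beta/k+p_i\ln k$. So these pairs have expected total scale at most $\beta+\pi(F)\ln k$.

With Lemma 12, we get $\mathbb E[T]=O(\beta\log nk)$. Hence the expected cost is at most $C\beta\log nk$ for an absolute constant $C$.

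### Removing the knowledge of $\beta$

Request $i$ can be served on its own at cost $m_i=\min\{p_i,d(s_i,t_i)\}\le\mathrm{OPT}$. Serve requests this way up to and including the first one with $m_i>0$, and set $\beta=m_i$.

Then simulate a fresh copy of the algorithm with guess $\beta$. If its action on some request $i$ would raise its cost above $4C\beta\log nk$, discard that action and serve the request on its own. Start a fresh copy on the remaining requests, with guess $\max\{2\beta,m_i\}$.

A phase with guess $\beta$ costs $O(\beta\log nk)$, including the request that started it. The guesses below $\mathrm{OPT}$ sum to at most $2\,\mathrm{OPT}$. The first guess that is at least $\mathrm{OPT}$ is at most $2\,\mathrm{OPT}$, and each later guess is exactly twice the previous one.

Given the past, the remaining requests are in uniformly random order, and their optimum is at most $\mathrm{OPT}$. By Markov's inequality, a phase with $\beta\ge\mathrm{OPT}$ is abandoned with conditional probability at most $1/4$. So the expected sum of all guesses is at most
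$$2\,\mathrm{OPT}+2\,\mathrm{OPT}\sum_{j\ge0}2^j4^{-j}=6\,\mathrm{OPT}.$$
This proves Theorem 4. For distinct pairs, take $k=n^2$. ∎

## 6. Excluded minors: proof of Theorem 5

Adding pendant vertices preserves the hypothesis, since $\gamma\ge1$.

**Hub rule.** Maintain loads $y_v$, initially zero. After a center step $(s,r)$, add $r$ to $y_v$ for each $v\in H(s,r)$. Make each such $v$ a hub if $y_v\ge4\gamma w_v$.

When $s$ becomes an $r$-center, $H(s,r)$ contains no hub, since $s$ is not $r$-anchored. So the load of a hub never increases again. Each increment is at most $w_v$, and therefore
$$Y_v\le y_v\le(4\gamma+1)w_v.$$
By (3), $\mathbb E[Y]=O(\log2k+\gamma)\cdot\mathrm{OPT}$.

It remains to bound $w(Q)$. Fix a scale $r$. The balls $B(s,r)$, $s\in C_r$, are connected and disjoint, and they contain no vertex of weight at least $r$. Contract each ball, and delete every other vertex except the hubs of weight at least $r$.

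The resulting minor has $|A_r|$ vertices. It has a distinct edge for each pair $(s,v)$ with $s\in C_r$ and $v\in Q\cap H(s,r)$. So there are at most $\gamma|A_r|$ such pairs. Summing over the scales and using (1),
$$4\gamma\,w(Q)\le\sum_{v\in Q}y_v\le\gamma\sum_r r|A_r|\le\gamma\,(Y+2w(Q)).$$
Thus $w(Q)\le Y/2$, and Lemma 6 gives the claimed ratio. If all penalties are infinite, the variables $U_i$ play no role, so the algorithm is deterministic. ∎
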